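\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Widom's Formula for Pairs of Semiclassical Spectral Projections}
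\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Widom's trace formula for the spectral projections of two semiclassical operators whose energy surfaces cross transversally. The result holds for Berezin--Toeplitz operators on compact K\"ahler manifolds and for pseudodifferential operators on $\R^d$. It gives the entanglement entropy of free fermions in a smooth confining potential in every dimension, confirming a formula conjectured by Deleporte and Lambert. For the von Neumann entropy the remainder is $\OO(h^{1-d})$, which is optimal. The proof uses the calculus of exotic symbols to obtain a trace formula at two scales whose product is $h$.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\omega)$ be a symplectic manifold of dimension $2d$ with Liouville measure $\mu=|\omega^d|/d!$, and let $f\mapsto\Op(f)$ be one of the following quantizations.
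\begin{itemize}
\item[(T)] $X$ is a compact K\"ahler manifold, $L\to X$ is a holomorphic line bundle whose Hermitian metric is locally $e^{-\varphi}$ with $i\partial\bar\partial\varphi=\omega$, $h=1/N$, and $\Op(f)=T_{N,f}$ is the Berezin--Toeplitz operator on $H^0(X,L^N)$.
\item[(W)] $X=T^*\R^d$, and $\Op(f)$ is the semiclassical Weyl quantization acting on $L^2(\R^d)$.
\end{itemize}
Take two self-adjoint operators $A,B$ of the calculus, with principal symbols $a,b$, and set
\[
P=\one(A\le0),\qquad Q=\one(B\le0).
\]
If $P$ and $Q$ commuted, $PQP$ would be a projection. We study the eigenvalues of $PQP$ that lie strictly between $0$ and $1$, by computing $\Tr f(PQP)$ for functions with $f(0)=f(1)=0$. Suppose that the hypersurfaces $\{a=0\}$ and $\{b=0\}$ cross transversally along a compact manifold $\Sigma$, and put
\begin{equation}\label{eq:v}
\fv=\int_\Sigma\frac{|\omega^{d-1}|}{(d-1)!},\qquad I(f)=\int_0^1\frac{f(t)}{t(1-t)}\dd t .
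\end{equation}
When $d=1$, $\fv$ is the number of crossings. In rough form, we prove the following.

\smallskip
\noindent\textbf{Main Result.} \emph{For every H\"older continuous $f:[0,1]\to\R$ vanishing at $0$ and $1$,}
\begin{equation}\label{eq:main}
(2\pi h)^{d-1}\Tr f(PQP)=\frac{\fv\, I(f)}{4\pi^2}\log\frac1h+\mathcal E_f(h),\qquad \mathcal E_f(h)=o\Big(\log\frac1h\Big).
\end{equation}
\emph{For smooth $f$, and for the entropy function, $\mathcal E_f(h)=\OO(1)$.}
\smallskip

The subject began with the translation invariant pair $P=\one_\Gamma(hD)$, $Q=\one_\Omega(x)$. Landau and Widom \cite{LW80} proved \eqref{eq:main} for intervals. Widom \cite{Wid82} conjectured the formula in higher dimensions, and Sobolev \cite{Sob13,Sob15} proved it. Gioev and Klich \cite{GK06} observed that it predicts a logarithmically enhanced area law for the entanglement entropy of the free Fermi gas, and this law was established by Leschke, Sobolev and Spitzer \cite{LSS14}. There are also versions for periodic potentials on the line \cite{PS18}, and for dilations of a region in the presence of a fixed compactly supported potential \cite{MS23}.

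For a trapped gas, $P=\one(-h^2\Delta+V\le E)$, and the Fermi surface varies from point to point. The asymptotics of the entropy and of the counting statistics were predicted in the physics literature \cite{CMV12,SLMS21}. Deleporte and Lambert \cite{DL24} proved \eqref{eq:main} for $f(t)=t(1-t)$ and $\overline\Omega\subset\{V<E\}$, with remainder $o(\log(1/h))$, and conjectured it for general $f$. Their upper and lower bounds for the entropy differ by an unbounded factor. To our knowledge the conjecture has remained open.

In the K\"ahler setting, Shabtai \cite{Sha21} showed that $\|[P,Q]\|\to1/2$ for certain spin operators. A different problem concerns Toeplitz operators whose symbol is an indicator function. It leads to an area law with no logarithm, see Charles and Estienne \cite{CE20} and Apredoaei \cite{Apr26}.

Our starting point is Oltman's exotic calculus \cite{Olt22}. Its idea is to admit symbols that vary on a scale shrinking with $h$, so that functions of a rescaled operator still obey composition and trace formulas. This suits \eqref{eq:main} because the logarithm counts scales. We split $P$ into pieces $\phi(A/\e)^2$, with $\e$ dyadic between $h$ and $1$. The piece at scale $\e$ fails to commute with $Q$ only where $|B|\lesssim h/\e$, and we show that all the pieces contribute the same amount, up to summable errors when $f$ is regular enough.

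\smallsection{Summary of Main Results} In the first two theorems, $A$ and $B$ satisfy the assumptions (H1) and (H2) of \S\ref{sec:hyp}. In case (T) these say only that $0$ is a regular value of $a$, of $b$, and of $(a,b)$.

\begin{theorem*}[\textbf{Widom's Formula}]
Let $f:[0,1]\to\R$ vanish at $0$ and $1$, and suppose that $\vartheta\mapsto f(\sin^2\vartheta)$ lies in the H\"older class $C^\beta(\R)$ for some $\beta>0$. Then \eqref{eq:main} holds with
\begin{equation}\label{eq:rem}
\mathcal E_f(h)=\begin{cases}\OO(1)&\text{if }\beta>1,\\
\OO\big((\log\tfrac1h)^{1-\beta'}\big)\text{ for every }\beta'<\beta&\text{if }\beta\le1.\end{cases}
\end{equation}
\end{theorem*}

\begin{theorem*}[\textbf{Eigenvalues and Commutators}]
Let $0<t_1<t_2<1$ and $p>0$. As $h\to0$,
\begin{align}
\frac{(2\pi h)^{d-1}}{\log(1/h)}\Tr\one_{[t_1,t_2]}(PQP)&\longrightarrow\frac{\fv}{4\pi^2}\log\frac{t_2(1-t_1)}{t_1(1-t_2)},\label{eq:count}\\
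\frac{(2\pi h)^{d-1}}{\log(1/h)}\|[P,Q]\|_p^p&\longrightarrow\frac{\fv}{2\pi^2}\int_0^1\big(t(1-t)\big)^{\frac p2-1}\dd t.\label{eq:comm}
\end{align}
If $\fv>0$, then $\|[P,Q]\|\to1/2$.
\end{theorem*}

Let $s_\alpha(t)=(1-\alpha)^{-1}\log(t^\alpha+(1-t)^\alpha)$ for $\alpha>0$, with the limiting value $s_1(t)=-t\log t-(1-t)\log(1-t)$. Let $\mathbb B^{k}$ be the unit ball of $\R^k$.

\begin{theorem*}[\textbf{Entanglement Entropy}]
Let $V\in C^\infty(\R^d;\R)$ with $\liminf_{|x|\to\infty}V>E$, and let $\Omega$ be a bounded open set with smooth boundary. Suppose that $E$ is a regular value of $V$ and of $V|_{\partial\Omega}$. Then \eqref{eq:main} and \eqref{eq:rem} hold for $P=\one(-h^2\Delta+V\le E)$ and $Q=\one_\Omega$, with
\begin{equation}\label{eq:vS}
\fv=2|\mathbb B^{d-1}|\int_{\partial\Omega\cap\{V<E\}}(E-V)^{\frac{d-1}2}\dd S .
\end{equation}
In particular, for $\alpha>1/2$ the R\'enyi entropy of $\Omega$ is
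\begin{equation}\label{eq:ent}
\Tr s_\alpha(QPQ)=\frac{1+\alpha}{24\alpha}\,\fv\,(2\pi h)^{1-d}\log\frac1h+\OO(h^{1-d}).
\end{equation}
For $0<\alpha\le1/2$ the same formula holds with remainder $o(h^{1-d}\log\frac1h)$.
\end{theorem*}

These statements are proven in Theorems \ref{thm:widom}, \ref{thm:count} and \ref{thm:fermions}. Theorem \ref{thm:TI} treats the translation invariant pair, where the bounded remainder for the entropy appears to be new for $d\ge2$. Unlike \cite{Sob15}, we do not treat boundaries with corners, and we do not claim that \eqref{eq:rem} is sharp for $\beta\le1$.

Two obstacles arise. First, one of the scales $\e$ and $h/\e$ is always at most $h^{1/2}$, so it lies beyond every class $S_\delta$ with $\delta<1/2$. We therefore apply the exotic calculus to $e^{isA}$ and $e^{itB}$ for $|s|,|t|\le h^{-1/10}$, and show by a commutator argument that larger times contribute negligibly to traces. Second, the rescaled operators $A/\e$ and $\e B/h$ do not commute in the limit, and their limiting commutator $\{a,b\}$ may vanish on part of $\Sigma$. We compare them with a family of one-dimensional models, uniformly in the value of $\{a,b\}$. No normal form is needed. The use of multiscale partitions and Schatten quasi-norms follows Sobolev \cite{Sob13,Sob14}, and the diagonalization of the model goes back to \cite{LW80}.

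\smallsection{Outline of Paper} Section \ref{sec:calc} recalls the calculus and states the assumptions. Section \ref{sec:two} proves Schatten bounds and a trace formula at two scales. Section \ref{sec:one} computes the contribution of a single scale, and is the core of the paper. Section \ref{sec:app} sums over scales and gives the applications. The model is worked out in Appendix \ref{app}.

\smallsection{Notation} We write $\|T\|$ for the operator norm, $s_j(T)$ for the singular values, and $\|T\|_p^p=\sum_js_j(T)^p$. For $0<p\le1$, the quantity $\|\cdot\|_p^p$ is subadditive. The Fourier transform is normalized by $\phi(x)=\int\hat\phi(s)e^{isx}\dd s$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. We fix $\chi\in C_0^\infty([-2,2];[0,1])$ with $\chi=1$ on $[-1,1]$. Constants $C$ may change from line to line, and are independent of $h$ and of the scales.

\section{The calculus}\label{sec:calc}

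\subsection{Symbols and Operators}

\begin{defi}[\textbf{Symbol Classes}]
For $\delta\in[0,1/2)$, let $S_\delta$ be the set of $h$-dependent $f\in C^\infty(X)$ with $|\partial^\alpha f|\le C_\alpha h^{-\delta|\alpha|}$ for all $\alpha$. In case (T), derivatives are taken in a fixed finite atlas.
\end{defi}

\begin{defi}[\textbf{Operator Classes}]
Let $\Psi$ consist of the operators $T=\Op(f)+R$ with $f\in S_0$ and $\|R\|=\OO(h^\infty)$. For compact $K\subset X$, we write $T\in\Psi_K$ if this holds with $\supp f\subset K$ and $\|R\|_1=\OO(h^\infty)$. We call $f_0\in S_0$ a principal symbol of $T$ if $T-\Op(f_0)\in h\Psi$.
\end{defi}

When an operator depends on further parameters, membership in these classes is meant uniformly in them. The constants in each of the following estimates depend on finitely many seminorms.

\begin{prop}[\textbf{Properties of the Quantization}]\label{prop:calc}
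In both cases (T) and (W):
\begin{enumerate}
\item $\Psi$ is an algebra, closed under adjoints, and $\Psi_K$ is an ideal in it. For $f,g\in S_0$ we have $\Op(f)\Op(g)=\Op(f\star g)+\OO(h^\infty)$, where $f\star g\in S_0$ is supported in $\supp f\cap\supp g$, and
\[
f\star g-fg\in hS_0,\qquad \tfrac ih(f\star g-g\star f)-\{f,g\}\in hS_0 .
\]
If $f$ is supported in a fixed compact set, the remainder is $\OO(h^\infty)$ in trace norm, and $\|\Op(f)\|_p^p=\OO(h^{-d})$ for all $p>0$. In case (W) the last bound also holds for $f$ bounded in the Schwartz space.
\item Let $G\in\Psi$ be self-adjoint with an $h$-independent real principal symbol $g$, and let $F\in C^\infty(\R)$. Then $F(G)\in\Psi$ has principal symbol $F(g)$, and has a full symbol supported in $g^{-1}(\supp F)$.
\item With $G$ as in (2), $T\in\Psi$ and $|s|\le1$, we have $e^{isG/h}Te^{-isG/h}\in\Psi$. Its principal symbol is that of $T$ composed with the time $s$ flow of $\{g,\cdot\}$.
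\item For $f,g\in S_\delta$ and $w\in S_0$ supported in a fixed compact set, $\|\Op(f)\|=\OO(1)$ and
\begin{gather*}
\|\Op(f)\Op(g)-\Op(fg)\|=\OO(h^{1-2\delta}),\\
(2\pi h)^d\Tr\big(\Op(w)\Op(f)\big)=\int_Xwf\dd\mu+\OO(h^{1-2\delta}).
\end{gather*}
\end{enumerate}
\end{prop}

For (W), see \cite[Chapters 7--9]{DS99} and \cite[Chapters 4, 11]{Zwo12}. For (T), parts (1) and (2) are standard \cite{Cha03}, and (4) is the exotic calculus of \cite[Theorems 2 and 6]{Olt22}. Part (3) is Egorov's theorem, which follows from (1) by iterating Duhamel's formula. We fix the sign of the Poisson bracket by (1). The rest of the proof uses no other property of the quantization.

\begin{lemma}[\textbf{Exponentials}]\label{lem:exp}
With $G$ as above, $\|e^{isG}-\Op(e^{isg})\|\le Ch^{7/10}$ for $|s|\le h^{-1/10}$.
\end{lemma}
\begin{proof}
In this range $e^{isg}$ is bounded in $S_{1/10}$. Proposition \ref{prop:calc}(4) gives
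\[
\partial_s\Op(e^{isg})=iG\Op(e^{isg})+\OO(h^{4/5}),
\]
and the claim follows from Duhamel's formula.
\end{proof}

\begin{lemma}[\textbf{Almost Orthogonality}]\label{lem:orth}
Let $G,G'\in\Psi$ be self-adjoint, $\phi\in C_0^\infty(\R)$ and $0<\e\le1$. If the intervals $I,J$ are at distance $\ell>0$, then for every $M$
\[
\|\one_I(G')\phi(G/\e)\one_J(G')\|\le C_M\big(h/(\e\ell)\big)^M .
\]
\end{lemma}
\begin{proof}
We have $\ad_{G'}^jG=\OO(h^j)$. Iterating the identity
\[
[G',e^{isG/\e}]=\frac{is}\e\int_0^1e^{iusG/\e}[G',G]e^{i(1-u)sG/\e}\dd u
\]
gives $\|\ad^M_{G'}e^{isG/\e}\|\le C_M\langle s\rangle^M(h/\e)^M$. Hence $\|\ad_{G'}^M\phi(G/\e)\|\le C_M(h/\e)^M$.

Say $I$ lies to the left of $J$. For $Y=\one_I(G')T\one_J(G')$ we have
\[
Y=-\int_0^\infty e^{uG'}[G',Y]e^{-uG'}\dd u,
\]
so $\|Y\|\le\ell^{-1}\|\one_I(G')[G',T]\one_J(G')\|$. Apply this $M$ times.
\end{proof}

\subsection{Standing Assumptions}\label{sec:hyp}
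Let $A,B\in\Psi$ be self-adjoint, with $h$-independent real principal symbols $a,b$. We assume:
\begin{itemize}
\item[(H1)] For some $\lambda>0$ the set $\{a\le\lambda,\ b\le\lambda\}$ is compact, and for all $p>0$
\[
\|\one(A\le\lambda)\one(B\le\lambda)\|_p^p=\OO(h^{-d}).
\]
\item[(H2)] $da\neq0$ on $\{a=0\}$, $db\ne0$ on $\{b=0\}$, and $da\wedge db\neq0$ on $\Sigma=\{a=b=0\}$.
\end{itemize}
Assumption (H1) is automatic in case (T). Multiplying $A$ and $B$ by a large constant changes neither $P$, $Q$ nor $\fv$. So we may assume that $\lambda\ge4$, and that on the compact set $\{a\le4,\ b\le4\}$ we have $da\ne0$ where $|a|\le4$, $db\ne0$ where $|b|\le4$, and $da\wedge db\ne0$ where both hold.

Let $\mu_\Sigma$ be the Leray measure on $\Sigma$, that is, the quotient of $\mu$ by $|da\wedge db|$. Write $c=\{a,b\}$. Since $da\wedge db\wedge\omega^{d-1}/(d-1)!=\pm c\,\omega^d/d!$, we have
\begin{equation}\label{eq:leray}
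\fv=\int_\Sigma|c|\dd\mu_\Sigma .
\end{equation}

\section{A trace formula at two scales}\label{sec:two}

\subsection{Decay of the Joint Wave Trace}

\begin{prop}[\textbf{Decay of Traces}]\label{prop:decay}
Let $K$ be compact, and let $\mathcal L$ be $\R^2$ or one of its coordinate axes. Suppose $s\,da+t\,db$ does not vanish on $K$ for any $(s,t)\in\mathcal L\setminus0$. Then there is $t_0>0$ such that, for $T\in\Psi_K$ and all $M$,
\[
|\Tr(Te^{isA}e^{itB})|\le C_Mh^{-d}\langle(s,t)\rangle^{-M},\qquad (s,t)\in\mathcal L,\quad|s|,|t|\le t_0/h .
\]
\end{prop}
\begin{proof}
Put $W=e^{isA}e^{itB}$ and $r=|(s,t)|$. Since $\|T\|_1=\OO(h^{-d})$, we may assume $r\ge1$. Choose finitely many real $g_j\in C_0^\infty(X)$ whose differentials span the cotangent space at each point of $K$. Let $G_j=\Op(g_j)$ and $D_j=(hr)^{-1}(WG_jW^*-G_j)$. Then
\[
D_j=\frac1r\int_0^se^{iuA}\tfrac ih[A,G_j]e^{-iuA}\dd u+\frac1r\int_0^te^{isA}e^{iuB}\tfrac ih[B,G_j]e^{-iuB}e^{-isA}\dd u .
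\]
By Proposition \ref{prop:calc}(3), $D_j\in\Psi$, and it has a real principal symbol
\[
d_j=\tfrac sr\{a,g_j\}+\tfrac tr\{b,g_j\}+\OO(t_0).
\]
For small $t_0$, the hypothesis gives $\sum d_j^2\ge1/C$ on $K$.

Let $w$ be a full symbol of $T$ supported in $K$, and set $T_j=\Op(wd_j/\sum_kd_k^2)$. Then $T=\sum T_jD_j+hT'$ with $T_j,T'\in\Psi_K$. By cyclicity,
\[
\Tr(T_jD_jW)=(hr)^{-1}\Tr(T_jWG_j-T_jG_jW)=(hr)^{-1}\Tr([G_j,T_j]W).
\]
Thus $\Tr(TW)=r^{-1}\Tr(T''W)$, where $T''=\sum h^{-1}[G_j,T_j]+hrT'$. As $hr\le2t_0$, the operator $T''$ lies in $\Psi_K$ uniformly in $(s,t)$. Repeating the argument $M$ times gives the result.
\end{proof}

\subsection{Schatten Bounds}

\begin{prop}[\textbf{Joint Spectral Windows}]\label{prop:window}
Let $\e,\eta\ge h$, and let $I\subset[-\e,\e]$ and $J\subset[-\eta,\eta]$ be intervals.
\begin{enumerate}
\item If $I,J\subset(-\infty,3]$, then $\|\one_I(A)\one_J(B)\|_2^2\le Ch^{-d}\e\eta$.
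\item If $I,J\subset(-\infty,2]$ and $\e\eta\ge h$, then $\|\one_I(A)\one_J(B)\|_p^p\le C_ph^{-d}\e\eta$ for every $p>0$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Choose smooth $\chi_1,\chi_2:\R\to[0,1]$, with $\chi_1=1$ on $[-3,3]$ and supported in $(-4,4)$, and with $\chi_2=1$ on $(-\infty,3]$ and supported in $(-\infty,4)$. By Proposition \ref{prop:calc},
\[
\chi_j(B)\chi_i(A)=\Op(w)+R,\qquad \|R\|=\OO(h^\infty),
\]
where $w$ is supported in $K_{ij}=a^{-1}(\supp\chi_i)\cap b^{-1}(\supp\chi_j)$. By (H1), $\|R\|_{1/2}^{1/2}=\OO(h^{-d})$. So $\|R\|_1\le\|R\|^{1/2}\|R\|_{1/2}^{1/2}=\OO(h^\infty)$, and $\chi_j(B)\chi_i(A)\in\Psi_{K_{ij}}$.

Proposition \ref{prop:decay} applies to $K_{11}$ with $\mathcal L=\R^2$, to $K_{12}$ with the $s$-axis, and to $K_{21}$ with the $t$-axis. Take a common $t_0$, and a Schwartz function $\varrho\ge\one_{[-1,1]}$ with $\supp\hat\varrho\subset[-t_0,t_0]$. If $\e,\eta\le3$, positivity gives
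\begin{align*}
\|\one_I(A)\one_J(B)\|_2^2&\le\Tr\big(\chi_1(B)\chi_1(A)\varrho(A/\e)\varrho(B/\eta)\big)\\
&=\e\eta\iint\hat\varrho(\e s)\hat\varrho(\eta t)\Tr\big(\chi_1(B)\chi_1(A)e^{isA}e^{itB}\big)\dd s\dd t,
\end{align*}
which is $\OO(h^{-d}\e\eta)$. If $\e\le3<\eta$, we bound $\one_J$ by $\chi_2$ instead and integrate in $s$ only. This gives $\OO(h^{-d}\e)$. The case $\eta\le3<\e$ is symmetric, and the case $\e,\eta>3$ follows from (H1).

(2) By symmetry assume $\e\le\eta$, and by (H1) assume $\e<1$. Let $\eta'=\min(\eta,1)$, so that $\e\le\eta'$ and $\e\eta'\ge h$. If $\eta\le1$, put $\psi=\chi(\cdot/\eta)$. Otherwise, let $\psi\in C_0^\infty((-\infty,3))$ be a fixed function equal to $1$ on the part of the spectrum of $B$ in $(-\infty,2]$. It suffices to estimate $Y=\one_I(A)\psi(B)$.

Put $n=h^{-d}\e\eta'\ge1$. For $1\le R\le1/\e$, let $Z=\one(|A|\le2R\e)\one_{\supp\psi}(B)$. Part (1) and Lemma \ref{lem:orth} give
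\[
\|Z\|_2^2\le CRn,\qquad\|Y-YZ\|\le C_MR^{-M}.
\]
Write $Z=Z'+Z''$, with $\operatorname{rank}Z'\le4CRn$ and $\|Z''\|\le1/2$. Then
\[
Y=YZ'(1-Z'')^{-1}+\OO(R^{-M}),
\]
so $s_j(Y)\le C_MR^{-M}$ for $j>4CRn$. It follows that
\[
s_j(Y)\le C_M\max\big((1+j/n)^{-M},\e^M\big).
\]
Taking $Mp\ge4$ and using (H1), we obtain
\[
\|Y\|_p^p\le C_pn+C_p\e^{2}\|Y\|_{p/2}^{p/2}\le C_p(n+h^{-d}\e^2)\le C_pn. \qedhere
\]
\end{proof}

\begin{lemma}[\textbf{Commutators at One Scale}]\label{lem:comm}
Let $\phi\in C_0^\infty((-\infty,0);\R)$, $h\le\e\le1$, $\eta=h/\e$ and $\Phi=\phi(A/\e)$. For $p>0$ and $R\ge1$,
\[
\|[Q,\Phi]\|_p^p\le C_ph^{1-d},\qquad\|[Q,\Phi]\one(|B|>R\eta)\|_p^p\le C_pR^{-1}h^{1-d}.
\]
\end{lemma}
\begin{proof}
All operators here are uniformly bounded, so we may take $p\le1$. Decompose $Q=\sum_{j\ge0}F_j$, where
\[
F_0=\one(-R\eta\le B\le0),\qquad F_j=\one(-2^jR\eta\le B<-2^{j-1}R\eta)\quad(j\ge1).
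\]
Then
\[
[Q,\Phi]\one(|B|>R\eta)=\sum_{j\ge0}F_j\Phi\one(B>R\eta)-\sum_{j\ge1}(1-Q)\Phi F_j .
\]
Let $Y$ be a term with index $j$. Lemma \ref{lem:orth} gives $\|Y\|\le C_M(2^jR)^{-M}$, and Proposition \ref{prop:window}(2) gives $\|Y\|_{p/2}^{p/2}\le C_p2^jRh^{1-d}$. Hence
\[
\|Y\|_p^p\le\|Y\|^{p/2}\|Y\|_{p/2}^{p/2}\le C_p(2^jR)^{-1}h^{1-d}.
\]
Summing proves the second estimate. For the first, take $R=1$ and use
\[
\|[Q,\Phi]\|_p^p\le2\|(1-Q)\Phi Q\|_p^p\le2\|\Phi F_0\|_p^p+2\sum_{j\ge1}\|(1-Q)\Phi F_j\|_p^p. \qedhere
\]
\end{proof}

\subsection{The Trace Formula}
For $h\le\e\le1$ we now write
\begin{equation}\label{eq:scales}
\eta=h/\e,\qquad\kappa=\e+\eta,\qquad\ba=A/\e,\qquad\bb=B/\eta,\qquad\tau=2\pi(2\pi h)^{d-1}\Tr .
\end{equation}
Note that $\kappa\ge h^{1/2}$. Put $\|T\|_{1,\tau}=\tau(|T|)$ and $\|T\|_{2,\tau}^2=\tau(T^*T)$. For functions on $\R$, let $\|\phi\|_{(M)}=\sum_{j\le M}\sup\langle x\rangle^M|\phi^{(j)}(x)|$.

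\begin{theorem}[\textbf{Two-Scale Trace Formula}]\label{thm:trace}
There exist $C,M_0$ with the following property. Let $w$ be smooth and supported in $K_0=\{|a|\le2,\ |b|\le2\}$. Let $\phi,\psi$ be smooth, with $\phi(\cdot/\e)$ and $\psi(\cdot/\eta)$ supported in $[-1,1]$. Then
\[
\Big|\tau\big(\Op(w)\phi(\ba)\psi(\bb)\big)-\int_\Sigma w\dd\mu_\Sigma\int_\R\phi\int_\R\psi\Big|\le C\kappa\|w\|_{C^{M_0}}\|\phi\|_{(M_0)}\|\psi\|_{(M_0)} .
\]
\end{theorem}
\begin{proof}
Each estimate below involves finitely many seminorms of $w,\phi,\psi$, and we suppress them. The trace equals $\tau(T\phi(\ba)\psi(\bb))$, where $T=\chi(B)\Op(w)\chi(A)\in\Psi_{K_0}$. This operator has principal symbol $w_0=\chi(a)\chi(b)w$.

We first restrict the frequencies. A dyadic decomposition in $\ba$ and $\bb$, together with Proposition \ref{prop:window}(2), shows that for any $\phi_1,\psi_1$
\begin{equation}\label{eq:tn}
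\|\chi(A)\phi_1(\ba)\psi_1(\bb)\chi(B)\|_{1,\tau}\le C\sup\langle x\rangle^2|\phi_1(x)|\,\sup\langle y\rangle^2|\psi_1(y)| .
\end{equation}
Take $t_0$ from Proposition \ref{prop:decay} for $K_0$. Define $\phi^\flat$ and $\psi^\flat$ by multiplying $\hat\phi(s)$ by $\chi(2\eta s/t_0)$, and $\hat\psi(t)$ by $\chi(2\e t/t_0)$. Then $\phi-\phi^\flat$ and $\psi-\psi^\flat$ are $\OO(\kappa)$ in the norm of \eqref{eq:tn}. So, up to an error $\OO(\kappa)$, the trace is
\begin{equation}\label{eq:FT}
\tau\big(T\phi^\flat(\ba)\psi^\flat(\bb)\big)=\iint_{|s|,|t|\le t_0/h}\widehat{\phi^\flat}(\e s)\,\widehat{\psi^\flat}(\eta t)\,\Theta(s,t)\dd s\dd t,
\end{equation}
where $\Theta(s,t)=(2\pi h)^d\Tr(Te^{isA}e^{itB})$.

We compare $\Theta$ with $\Theta_0(s,t)=\int w_0e^{i(sa+tb)}\dd\mu$. The map $(a,b)$ is a submersion near $K_0$, so it pushes $w_0\dd\mu$ forward to a density in $C_0^\infty(\R^2)$. Hence $\Theta_0$ is a Schwartz function, and
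\[
\iint\Theta_0\dd s\dd t=4\pi^2\int_\Sigma w\dd\mu_\Sigma .
\]
For $|s|,|t|\le h^{-1/10}$, Lemma \ref{lem:exp} and Proposition \ref{prop:calc}(4) give $\Theta=\Theta_0+\OO(h^{7/10})$. On the rest of the domain of integration, both functions have $L^1$ norm $\OO(h^\infty)$, by Proposition \ref{prop:decay}. Thus replacing $\Theta$ by $\Theta_0$ in \eqref{eq:FT} costs $\OO(h^{1/2})=\OO(\kappa)$. Finally,
\[
\widehat{\phi^\flat}(\e s)\widehat{\psi^\flat}(\eta t)=\frac1{4\pi^2}\int\phi\int\psi+\OO(\kappa|(s,t)|),
\]
and the result follows.
\end{proof}

\section{The contribution of one scale}\label{sec:one}

From now on fix $\phi\in C_0^\infty((-2,-1/2);[0,1])$ such that $\sum_{j\in\Z}\phi(2^jx)^2=1$ for $x<0$. Then $\int\phi(x)^2|x|^{-1}\dd x=\log2$.

\subsection{The Model}
For real $c\ne0$, the model with parameter $c$ is
\[
\ba=x,\qquad\bb=ic\,\partial_x\quad\text{on }L^2(\R),\qquad\tau_c=2\pi|c|\Tr .
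\]
For $c=0$, we let $\ba=x$ and $\bb=y$ be the coordinate functions on $\R^2$, and let $\tau_0$ be the Lebesgue integral. In each model $P=\one(\ba\le0)$ and $Q=\one(\bb\le0)$. For every $c$ we have
\begin{gather}
e^{is\ba}e^{it\bb}=e^{it\bb}e^{istc}e^{is\ba},\label{eq:weyl}\\
\tau_c\big(\phi_1(\ba)\psi_1(\bb)\big)=\int\phi_1\int\psi_1,\qquad\|\one_I(\ba)\one_J(\bb)\|_{2,\tau_c}^2=|I||J|,\label{eq:modeltr}
\end{gather}
where $\phi_1,\psi_1\in C_0^\infty(\R)$ and $I,J$ are intervals.

An expression $W$ in $\ba$ and $\bb$ can be evaluated for the operators \eqref{eq:scales} or in any of the models. We write $\tau(W)$ in the first case, and define
\[
\tau_\Sigma(W)=\int_\Sigma\tau_{c(z)}(W)\dd\mu_\Sigma(z).
\]
Only a bounded set of values of $c$ occurs in this integral. By Lemma \ref{lem:model} and \eqref{eq:leray}, for polynomials with $f(0)=f(1)=0$,
\begin{equation}\label{eq:modelvalue}
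\tau_\Sigma\big(\phi(\ba)f(PQP)\phi(\ba)\big)=\frac{\log2}{2\pi}\,\fv\,I(f).
\end{equation}

\subsection{Comparison with the Model}

\begin{theorem}[\textbf{One Scale}]\label{thm:one}
There exist $\kappa_0,\gamma,C>0$ with the following property. Let $\kappa\le\kappa_0$ and $m=\log(1/\kappa)$. Let $f$ be a real polynomial of degree at most $k$, with $f(0)=f(1)=0$ and $|f|\le1$ on $[0,1]$. Then
\[
\Big|\tau\big(\phi(\ba)f(PQP)\phi(\ba)\big)-\frac{\log2}{2\pi}\,\fv\,I(f)\Big|\le(Cm)^{2k+4}\kappa^\gamma .
\]
\end{theorem}

The exponent $\gamma$ does not depend on $k$. This is what will allow a bounded remainder for the entropy.

\begin{proof}
Let $R\ge1$ be a parameter with $4R\kappa\le1$, and put
\[
\zeta=\phi(\ba)\chi(\bb/R),\qquad Z=\chi(\ba/2)\chi(\bb/2R).
\]
By Proposition \ref{prop:window}, $\|\zeta\|_{2,\tau}^2+\|Z\|_{1,\tau}\le CR$. In the models, $\|\zeta\|_{2,\tau_c}^2\le CR$ by \eqref{eq:modeltr}.

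\smallskip
\noindent\textbf{Step 1: Products of exponentials}

Let $U$ be a finite product whose $j$th factor is $e^{is_j\ba}$ or $e^{is_j\bb}$, and let $\rho=1+\sum|s_j|$. We claim that
\begin{equation}\label{eq:step1}
|\tau(UZ)-\tau_\Sigma(UZ)|\le C\kappa(R\rho)^{M_1},
\end{equation}
where $C$ and $M_1\ge1$ do not depend on the number of factors.

The operator $\bc=i[\ba,\bb]=\frac ih[A,B]\in\Psi$ is self-adjoint, with principal symbol $c$. We have $\|[\ba,\bc]\|+\|[\bb,\bc]\|\le C\kappa$. Therefore
\[
e^{is\ba}\bb e^{-is\ba}=\bb+s\bc+\OO(\kappa s^2).
\]
For bounded self-adjoint $G,G'$, the norms of $e^{i(G+G')}-e^{iG}e^{iG'}$ and of $[e^{iG},e^{iG'}]$ are at most $\|[G,G']\|$. This yields
\[
e^{is\ba}e^{it\bb}=e^{it\bb}e^{ist\bc}e^{is\ba}+\OO\big(\kappa|st|(|s|+|t|)\big).
\]
Now move the factors $e^{is_j\bb}$ of $U$ to the left, one at a time. Moving the $j$th factor costs $\OO(\kappa|s_j|\rho^2)$, so
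\[
U=e^{it_*\bb}e^{i\Lambda\bc}e^{is_*\ba}+\OO(\kappa\rho^3),\qquad|s_*|,|t_*|\le\rho,\quad|\Lambda|\le\rho^2 .
\]
By \eqref{eq:weyl}, the same formula is exact in every model, with $c$ in place of $\bc$ and the same $s_*,t_*,\Lambda$.

Put $\phi_1(x)=e^{is_*x}\chi(x/2)$ and $\psi_1(y)=e^{it_*y}\chi(y/2R)$. By cyclicity,
\[
\tau(UZ)=\tau\big(\chi(B)e^{i\Lambda\bc}\chi(A)\,\phi_1(\ba)\psi_1(\bb)\big)+\OO(\kappa\rho^3R).
\]
Let $w=\chi(a)\chi(b)e^{i\Lambda c}$. For some fixed $M$,
\[
\|\chi(B)e^{i\Lambda\bc}\chi(A)-\Op(w)\|\le Ch^{7/10}\rho^{M}.
\]
For $|\Lambda|\le h^{-1/10}$ this follows from Lemma \ref{lem:exp} and Proposition \ref{prop:calc}. For larger $|\Lambda|$ it holds because $h^{7/10}\rho^{14}\ge1$ and $\|\Op(w)\|$ is polynomially bounded in $\rho$. Theorem \ref{thm:trace} now gives
\[
\tau(UZ)=\int_\Sigma e^{i\Lambda c}\dd\mu_\Sigma\int\phi_1\int\psi_1+\OO\big(\kappa(R\rho)^{M_1}\big).
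\]
By \eqref{eq:modeltr}, the main term is $\tau_\Sigma(UZ)$. This proves \eqref{eq:step1}.

\smallsection{Summary of step 1} The pair $(\ba,\bb)$ satisfies the Weyl relations up to $\OO(\kappa)$, with $\bc$ almost central. The trace formula distributes the value of $\bc$ over $\Sigma$.

\smallskip
\noindent\textbf{Step 2: Products of smooth functions}

Fix
\[
\theta=\kappa^{1/(2M_1+1)},\qquad R=\theta^{-1/4},
\]
and take $\kappa_0$ so small that $\theta\le1/4$ and $4R\kappa\le1$. Let $F:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Define
\[
q(x)=F(x/\theta)\chi(\theta^2x),\qquad r(x)=\chi(x/\theta)+1-\chi(2\theta^2x).
\]
Then $0\le q\le1$ and
\begin{equation}\label{eq:qr}
|\one_{(-\infty,0]}(x)-q(x)|^2\le r(x)\le\one(|x|\le2\theta)+4\theta^4x^2 .
\end{equation}

By a \emph{letter} we mean one of the functions $q$, $r$, $\phi$, $\chi(\cdot/R)^2$, applied to $\ba$ or to $\bb$. Each of these functions has the form $\int e^{isx}\dd\nu(s)$ with
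\[
\int(1+\theta|s|)^M\dd|\nu|(s)\le C_Mm\quad\text{for all }M.
\]
For $q$ this follows from $|\hat q(s)|\le C_M\min(\theta^{-2},|s|^{-1}\langle\theta s\rangle^{-M})$, and for the others it follows by scaling. Since $\rho\le\theta^{-1}\prod(1+\theta|s_j|)$, a product $W$ of $n$ letters can be written as
\begin{equation}\label{eq:expand}
W=\int U\dd\nu,\qquad\int\rho^M\dd|\nu|\le(C_Mm)^n\theta^{-M},
\end{equation}
with $U$ as in Step 1. The measure $\nu$ is the same for the operators and for the models.

By cyclicity and the supports of the cutoffs,
\[
\tau(\zeta^*W\zeta)=\tau\big(\chi(\bb/R)^2\phi(\ba)W\phi(\ba)Z\big),
\]
and likewise for $\tau_\Sigma$. The factor in front of $Z$ is a product of $n+3$ letters. So \eqref{eq:step1} and \eqref{eq:expand} give
\begin{equation}\label{eq:step2}
|\tau(\zeta^*W\zeta)-\tau_\Sigma(\zeta^*W\zeta)|\le(Cm)^{n+3}\kappa\theta^{-2M_1}=(Cm)^{n+3}\theta .
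\end{equation}

\smallsection{Summary of step 2} The comparison extends to smoothed projections. Each additional letter costs only a logarithmic factor.

\smallskip
\noindent\textbf{Step 3: Products of projections}

We first work in a model. For $U$ as in Step 1, \eqref{eq:weyl} gives $U^*\ba U=\ba+u$ for a real number $u$ with $|u|\le C\rho$. By \eqref{eq:modeltr} and the identity $[\bb,\phi(\ba)]=ic\phi'(\ba)$, we have
\begin{gather*}
\|\one(|\ba+u|\le2\theta)\zeta\|_{2,\tau_c}^2+\|\one(|\bb+u|\le2\theta)\zeta\|_{2,\tau_c}^2\le C\theta R,\\
\|\ba\zeta\|_{2,\tau_c}+\|\bb\zeta\|_{2,\tau_c}\le CR^{3/2}.
\end{gather*}
So \eqref{eq:qr} gives
\[
\|r(\ba)^{1/2}U\zeta\|_{2,\tau_c}\le C(\theta R)^{1/2}+C\theta^2\rho R^{3/2}.
\]
The same bound holds with $\bb$ in place of $\ba$.

Let $Y$ be a product of fewer than $n$ letters. Integrating the last bound against the measure in \eqref{eq:expand}, we obtain
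\[
\tau_c(\zeta^*Y^*r(\ba)Y\zeta)\le(Cm)^{2n}\theta^{3/4}.
\]
Now $Y^*r(\ba)Y$ is itself a product of at most $2n-1$ letters. Hence \eqref{eq:step2} transfers this bound to $\tau$, with $(Cm)^{2n+2}$ in place of $(Cm)^{2n}$. By \eqref{eq:qr}, both for the operators and in the models,
\begin{equation}\label{eq:smooth}
\|(P-q(\ba))Y\zeta\|_{2}+\|(Q-q(\bb))Y\zeta\|_{2}\le(Cm)^{n+1}\theta^{3/8}.
\end{equation}
Here the norm is $\|\cdot\|_{2,\tau}$ or $\|\cdot\|_{2,\tau_c}$ respectively.

Let $W$ be a product of $n$ factors, each equal to $P$ or $Q$. Replace them by $q(\ba)$ or $q(\bb)$, one at a time, starting from the right. By \eqref{eq:smooth} and the Cauchy--Schwarz inequality, each replacement changes $\tau(\zeta^*W\zeta)$ and $\tau_\Sigma(\zeta^*W\zeta)$ by at most
\[
CR^{1/2}(Cm)^{n+1}\theta^{3/8}=C(Cm)^{n+1}\theta^{1/4}.
\]
Combining this with \eqref{eq:step2} and increasing $C$, we get
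\[
|\tau(\zeta^*W\zeta)-\tau_\Sigma(\zeta^*W\zeta)|\le(Cm)^{n+3}\theta^{1/4}.
\]
The absolute values of the coefficients of $f$ sum to at most $C^k$, since $|f|\le1$ on $[0,1]$. Also $(PQP)^j=P(QP)^j$ has $2j+1$ factors. Therefore
\begin{equation}\label{eq:step3}
|\tau(\zeta^*f(PQP)\zeta)-\tau_\Sigma(\zeta^*f(PQP)\zeta)|\le(Cm)^{2k+4}\theta^{1/4}.
\end{equation}

\smallsection{Summary of step 3} The error made in smoothing a projection is dominated by a smooth word. It can therefore be estimated in the model, where exponentials act by translations.

\smallskip
\noindent\textbf{Step 4: Removal of the cutoff}

Markov's inequality gives $|f(t)|\le4k^2t(1-t)$ on $[0,1]$. We have
\begin{equation}\label{eq:JJ}
PQP-(PQP)^2=PQ(1-P)QP,\qquad(1-P)QP\phi(\ba)=(1-P)[Q,\phi(\ba)].
\end{equation}
It follows that
\[
\big|\tau\big(\phi(\ba)f(PQP)\phi(\ba)\big)-\tau(\zeta^*f(PQP)\zeta)\big|\le4k^2\|[Q,\phi(\ba)]\one(|\bb|>R)\|_{2,\tau}^2 .
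\]
By Lemma \ref{lem:comm}, the right-hand side is at most $Ck^2/R=Ck^2\theta^{1/4}$. The same holds in the models, by Lemma \ref{lem:model}. Together with \eqref{eq:step3} and \eqref{eq:modelvalue}, this proves the theorem with $\gamma=1/(8M_1+4)$.
\end{proof}

\section{Widom's formula and its applications}\label{sec:app}

\subsection{Summation over Scales}

\begin{theorem}[\textbf{Widom's Formula}]\label{thm:widom}
Assume (H1) and (H2). Let $f:[0,1]\to\R$ vanish at $0$ and $1$, and suppose $g(\vartheta)=f(\sin^2\vartheta)$ belongs to $C^\beta(\R)$ with $\beta>0$. Then \eqref{eq:main} holds with the remainder \eqref{eq:rem}.
\end{theorem}
\begin{proof}
Put $\Delta_0=PQP-(PQP)^2$. By (H1), this operator lies in every Schatten class.

\smallskip
\noindent\textbf{Step 1: A bound at each scale}

Let $0<\sigma\le1$, and let $0\le\Phi\le P$ be a function of $A$. For a unit vector $e$, H\"older's inequality gives $\langle\Delta_0^\sigma\Phi e,\Phi e\rangle\le\langle\Delta_0\Phi e,\Phi e\rangle^\sigma$. Sum this over an orthonormal eigenbasis of $\Phi\Delta_0\Phi$ and use the first identity in \eqref{eq:JJ}. We get
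\[
\Tr(\Phi\Delta_0^\sigma\Phi)\le\|(1-P)Q\Phi\|_{2\sigma}^{2\sigma}.
\]
Choose $J\in\Z$ with $h\le2^{-J}<2h$, and put $\Phi_j=\phi(2^jA)$ for $0\le j\le J$. Let $\Phi_+=\one(-2h\le A\le0)$. Let $\Phi_-=\phi_-(A)$, where $\phi_-\in C_0^\infty((-\infty,0);[0,1])$ equals $1$ on the part of the spectrum of $A$ in $(-\infty,-1]$. For each of these operators,
\begin{equation}\label{eq:local}
\Tr(\Phi\Delta_0^\sigma\Phi)\le C_\sigma h^{1-d}.
\end{equation}
For $\Phi_j$ and $\Phi_-$ this follows from Lemma \ref{lem:comm}, because $(1-P)Q\Phi=(1-P)[Q,\Phi]$. For $\Phi_+$ it follows from Proposition \ref{prop:window}(2), applied to $\Phi_+Q$.

Let $\beta_0=\min(\beta,1)$. Then $|f(t)|\le C(t(1-t))^{\beta_0/2}$. Moreover
\[
0\le P-\sum_{j=0}^J\Phi_j^2\le\Phi_-^2+\Phi_+^2 .
\]
So \eqref{eq:local} gives
\begin{equation}\label{eq:sum}
\tau(f(PQP))=\sum_{j=0}^J\tau\big(\Phi_jf(PQP)\Phi_j\big)+\OO(1),
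\end{equation}
and each term of the sum is $\OO(1)$.

\smallskip
\noindent\textbf{Step 2: Polynomial approximation}

The function $g$ is even and $\pi$-periodic. Its de la Vall\'ee Poussin means approximate it with error $\OO(k^{-\beta})$, and have uniformly bounded H\"older seminorms of order $\beta_0$. They are polynomials in $t=\sin^2\vartheta$. Subtracting an affine function of $t$ of size $\OO(k^{-\beta})$, we obtain polynomials $f_k$ of degree at most $k$ that vanish at $0$ and $1$ and satisfy
\[
|f(t)-f_k(t)|\le C\min\big(k^{-\beta},(t(1-t))^{\beta_0/2}\big).
\]
Fix $0<\beta'<\beta''<\beta$. Taking a geometric mean of the two bounds, we find $\sigma\in(0,1]$ such that
\[
|f(t)-f_k(t)|\le Ck^{-\beta''}(t(1-t))^\sigma .
\]
By \eqref{eq:local}, replacing $f$ by $f_k$ changes each term of \eqref{eq:sum} by $\OO(k^{-\beta''})$. It also changes $I(f)$ by $\OO(k^{-\beta''})$.

\smallskip
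\noindent\textbf{Step 3: Summation}

At the scale $\e=2^{-j}$ we have $\kappa\le2^{1-\min(j,J-j)}$. If $\kappa\le\kappa_0$, apply Theorem \ref{thm:one} to a fixed multiple of $f_k$, with $k=\lceil m^{\beta'/\beta''}\rceil$. Since $k\log m=o(m)$, the error $(Cm)^{2k+4}\kappa^\gamma$ is $\OO(e^{-\gamma m/2})$. Hence
\[
\tau\big(\Phi_jf(PQP)\Phi_j\big)=\frac{\log2}{2\pi}\,\fv\,I(f)+\OO\big((1+\min(j,J-j))^{-\beta'}\big).
\]
The number of $j$ with $\kappa>\kappa_0$ is bounded, and for these the same estimate follows from Step 1.

Insert this into \eqref{eq:sum}, and use $(J+1)\log2=\log(1/h)+\OO(1)$. If $\beta>1$, we take $\beta'>1$, and the errors sum to $\OO(1)$. If $\beta\le1$, they sum to $\OO(J^{1-\beta'})$.
\end{proof}

\subsection{Eigenvalues and Commutators}

\begin{theorem}[\textbf{Eigenvalues and Commutators}]\label{thm:count}
Under (H1) and (H2), the limits \eqref{eq:count} and \eqref{eq:comm} hold. If $\fv>0$, then $\|[P,Q]\|\to1/2$.
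\end{theorem}
\begin{proof}
For \eqref{eq:count}, approximate $\one_{[t_1,t_2]}$ from above and below by functions in $C_0^\infty((0,1))$. The commutator is
\[
[P,Q]=PQ(1-P)-(1-P)QP .
\]
By \eqref{eq:JJ}, its nonzero singular values are those of $(PQP-(PQP)^2)^{1/2}$, each repeated twice. So \eqref{eq:comm} is Theorem \ref{thm:widom} with $f(t)=2(t(1-t))^{p/2}$. The same description gives $\|[P,Q]\|\le1/2$. If $\fv>0$, then by \eqref{eq:count} every neighborhood of $1/2$ contains eigenvalues of $PQP$ once $h$ is small.
\end{proof}

\subsection{Trapped Fermions}

\begin{theorem}[\textbf{Entanglement Entropy}]\label{thm:fermions}
Let $V\in C^\infty(\R^d;\R)$ with $\liminf_{|x|\to\infty}V>E$, and let $\Omega$ be bounded and open with smooth boundary. Suppose $E$ is a regular value of $V$ and of $V|_{\partial\Omega}$. Let $H=-h^2\Delta+V$, $P=\one(H\le E)$ and $Q=\one_\Omega$. Then the conclusions of Theorems \ref{thm:widom} and \ref{thm:count} hold, with $\fv$ given by \eqref{eq:vS}. Formula \eqref{eq:ent} holds for $\alpha>1/2$, and for all $\alpha>0$ it holds with remainder $o(h^{1-d}\log\frac1h)$.
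\end{theorem}

The condition on $V|_{\partial\Omega}$ is automatic when $\overline\Omega\subset\{V<E\}$, which is the setting of \cite{DL24}.

\begin{proof}
Choose $\e_1>0$ with $E+2\e_1<\liminf V$. Let $F$ be smooth and nondecreasing, with $F(t)=t$ near $0$ and $F$ locally constant for $|t|\ge\e_1$. Put $A=F(H-E)$, so that $P=\one(A\le0)$.

We check that $A\in\Psi$. Take $\tilde V$ bounded together with all its derivatives, equal to $V$ on a large ball, and at least $E+2\e_1$ outside that ball. Let $\tilde H=-h^2\Delta+\tilde V$. Each of $H$ and $\tilde H$ has $\OO(h^{-d})$ eigenvalues below $E+\e_1$. By Agmon estimates \cite[Chapter 6]{DS99}, the corresponding eigenfunctions of either operator, multiplied by a fixed cutoff, are $\OO(h^\infty)$ quasimodes of the other. It follows that
\[
\|F(H-E)-F(\tilde H-E)\|=\OO(h^\infty).
\]
By \cite[Chapter 8]{DS99}, $A\in\Psi$ with principal symbol $a=F(|\xi|^2+V-E)$. The eigenvalue count also gives (H1) for any $0<\lambda<F(\e_1)$.

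Let $B$ be multiplication by a smooth defining function $b(x)$ of $\Omega$, negative in $\Omega$ and constant outside a compact set. Then $Q=\one(B\le0)$ and
\[
\Sigma=\{(x,\xi):x\in\partial\Omega,\ |\xi|^2=E-V(x)\}.
\]
Near $\{a=0\}$ we have $da=2\xi\cdot d\xi+dV$. So the assumptions on $E$ give (H2).

Restriction of covectors maps $\Sigma$ to $T^*\partial\Omega$, and pulls the canonical symplectic form back to $\omega|_\Sigma$. Its image is $\{|\xi'|^2\le E-V\}$, and it is two-to-one over $\{|\xi'|^2<E-V\}$. This gives \eqref{eq:vS}.

Finally, $PQP$ and $QPQ$ have the same nonzero eigenvalues. The function $s_\alpha(\sin^2\vartheta)$ lies in $C^\beta$ for every $\beta<2\alpha$, and $I(s_\alpha)=\pi^2(1+\alpha)/(6\alpha)$, see \cite{LSS14}. Theorem \ref{thm:widom} now gives the entropy asymptotics.
\end{proof}

\begin{rem}[\textbf{Optimality}]
Replacing $(h,V,E)$ by $(2h,4V,4E)$ leaves $P$ unchanged. When $\fv>0$, it changes the main term of \eqref{eq:ent} by a nonzero multiple of $h^{1-d}$. So the remainder cannot be $o(h^{1-d})$ in general.
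\end{rem}

\begin{rem}[\textbf{Counting Statistics}]
The $k$th cumulant of the number of particles in $\Omega$ is $\Tr c_k(QPQ)$, where $c_2=t(1-t)$ and $c_{k+1}=t(1-t)c_k'$. We have $I(c_2)=1$ and $I(c_k)=0$ for $k\ge3$. Hence every cumulant of order at least three is $\OO(h^{1-d})$. Also, the von Neumann entropy equals $\pi^2/3$ times the variance up to $\OO(h^{1-d})$, the ratio predicted in \cite{CMV12}.
\end{rem}

\begin{rem}[\textbf{Critical Energies}]
Away from $\Sigma$, the condition $da\neq0$ was used only for the case $\e\le3<\eta$ of Proposition \ref{prop:window}(1). That case also follows if $H$ has $\OO(h^{-d}\e)$ eigenvalues in $[E-\e,E+\e]$ for all small $\e\ge h$. For $d\ge2$, Ivrii's sharp Weyl law gives this bound with no condition on $dV$ \cite{Ivr16}. So for $d\ge2$, the energy $E$ need not be a regular value of $V$.
\end{rem}

\subsection{The Translation Invariant Case}

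\begin{theorem}[\textbf{Widom's Original Setting}]\label{thm:TI}
Let $\Gamma,\Omega\subset\R^d$ be bounded open sets with smooth boundaries, and let $P=\one_\Gamma(hD)$ and $Q=\one_\Omega(x)$. Then \eqref{eq:main} and \eqref{eq:rem} hold with
\[
\fv=\int_{\partial\Omega}\int_{\partial\Gamma}|n_x\cdot n_\xi|\dd S_\xi\dd S_x,
\]
where $n_x$ and $n_\xi$ are the unit normals.
\end{theorem}
\begin{proof}
Take $A=a(hD)$ and $B=b(x)$, where $a$ and $b$ are smooth defining functions equal to $1$ outside a compact set. Then (H2) is clear. For $u\in C_0^\infty(\R^d)$, the Weyl symbol of $u(hD)u(x)$ is bounded in the Schwartz space. This gives (H1) with $\lambda=1/2$. The value of $\fv$ follows from \eqref{eq:leray}.
\end{proof}

\appendix

\section{The model worked out}\label{app}

\begin{lemma}[\textbf{Exact Computations}]\label{lem:model}
Let $f$ be a polynomial with $f(0)=f(1)=0$, and let $R\ge1$. In the model with parameter $c$,
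\begin{gather*}
\tau_c\big(\phi(\ba)f(PQP)\phi(\ba)\big)=\frac{\log2}{2\pi}\,|c|\,I(f),\\
\|[Q,\phi(\ba)]\one(|\bb|>R)\|_{2,\tau_c}^2\le Cc^2/R .
\end{gather*}
\end{lemma}
\begin{proof}
If $c=0$, all the operators commute and both left-hand sides vanish. Let $c\ne0$. The kernel of $Q$ is
\[
\tfrac12\delta(x-x')\pm\frac1{2\pi i}\operatorname{p.v.}\frac1{x-x'},
\]
with the sign determined by that of $c$. The substitution $x=-e^u$ defines a unitary map from the range of $P$ onto $L^2(\R_u)$. It turns $PQP$ into convolution with
\[
\tfrac12\delta(u)\mp\frac1{2\pi i}\operatorname{p.v.}\frac1{2\sinh(u/2)} .
\]
We have
\[
\operatorname{p.v.}\int\frac{e^{-i\xi u}}{2\sinh(u/2)}\dd u=-i\pi\tanh\pi\xi .
\]
So this convolution is the Fourier multiplier $t(\xi)=\frac12(1\pm\tanh\pi\xi)$, which satisfies $|t'|=2\pi t(1-t)$. Therefore
\[
\Tr\big(\phi(\ba)f(PQP)\phi(\ba)\big)=\int\phi(-e^u)^2\dd u\cdot\frac1{2\pi}\int f(t(\xi))\dd\xi=\frac{\log2}{4\pi^2}I(f).
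\]
Multiplying by $2\pi|c|$ gives the first formula.

In the spectral representation of $\bb$, the operator $\phi(\ba)$ has kernel $|c|^{-1}\hat\phi((y'-y)/c)$. The kernel of $[Q,\phi(\ba)]\one(|\bb|>R)$ has the same modulus on $\{yy'<0,\ |y'|>R\}$, and vanishes elsewhere. Its squared norm is therefore at most
\[
\frac{2\pi}{|c|}\int_{|v|>R}|v|\,|\hat\phi(v/c)|^2\dd v\le\frac{2\pi c^2}R\int s^2|\hat\phi(s)|^2\dd s. \qedhere
\]
\end{proof}

\end{document}
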